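\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ch}{\mathsf{e}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\osc}{\mathrm{osc}}

\title[Decay Rates for Massive Dirac Waves]{Decay Rates for Massive Dirac Waves in the Kerr--Newman Geometry without Angular Momentum Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local decay of massive Dirac waves outside a non-extreme Kerr or Kerr--Newman black hole is analyzed for general smooth, compactly supported data. The rate $t^{-5/6}$ was known for finitely many angular modes. We prove that after summation over all modes it holds in the mean square over time and is sharp, whereas as a pointwise bound it fails for generic data. Pointwise we obtain the rate $t^{-5/6+1/25}$. The proof combines invariant disk estimates for the Riccati equation along complex paths with an exact formula for the Green's function below the mass threshold.
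\end{abstract}

\maketitle

\section{Introduction}

Linear field equations outside a rotating black hole separate into ordinary differential equations. To learn how a general solution decays, one must control these equations uniformly in the separation constants. This need was the origin of the invariant disk estimates of Finster and Smoller~\cite{FS}. For massless fields the long-time behavior is by now well understood, from the wave equation~\cite{DRS} to the nonlinear stability of the Kerr family~\cite{H, Sz}.

Much less is known for massive fields. A massive particle can stay on a stable Kepler orbit, and so there are infinitely many almost bound states, with lifetimes that grow faster than exponentially in the angular momentum. For the Klein--Gordon equation on a rotating black hole, some of them turn into growing modes~\cite{SR}. The Dirac equation has a positive conserved norm, which excludes growth. Finster, Kamran, Smoller and Yau proved that its solutions decay locally~\cite{FKSY1}, and they found the rate $t^{-5/6}$ for data with {\em finitely many} angular modes~\cite{FKSY2}. To our knowledge, no rate at all has been obtained for general data on a rotating black hole.

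The closest results concern the Klein--Gordon equation on spherically symmetric black holes, where the same rate was predicted in~\cite{KT}. Pasqualotto, Shlapentokh-Rothman and Van de Moortel~\cite{PSV} proved it for each angular mode and identified the oscillating profile. Shlapentokh-Rothman and Van de Moortel~\cite{SV} summed over the modes. They obtained $t^{-5/6+1/23}$ up to and including the horizon, and $t^{-5/6+\varepsilon}$ under the exponent pair conjecture of number theory. Here we treat the Dirac equation for all non-extreme rotation parameters, and we decide in which sense the exponent $5/6$ itself survives the summation.

To state the result, let $M^2>a^2+Q^2$ with $M>0$, let $r_+$ be the larger zero of $\Delta=r^2-2Mr+a^2+Q^2$, and define $u\in\R$ and $f$ by
\[ \frac{du}{dr}=\frac{r^2+a^2}{\Delta}\:,\qquad f=\frac{\sqrt{\Delta}}{r^2+a^2}\qquad (r>r_+)\:. \]
The particle has mass $m>0$ and charge $\ch$. As in~\cite{FKSY2} we assume that
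\begin{equation} \label{attr}
|\ch Q|<mM\:,
\end{equation}
which is automatic in the Kerr geometry. We use the separated form of the Dirac equation~\cite{C}, as given in~\cite[Section~2]{FKSY1}, writing the radial components there as $X_\pm=p\pm iq$. With the Pauli matrices $\sigma_j$ and $J=i\sigma_2$, the radial and angular operators are
\begin{align*}
h(k,\lambda)&=-J\partial_u-\frac{ak+\ch Qr}{r^2+a^2}+f\,(mr\,\sigma_3+\lambda\,\sigma_1)\:,\\
\A(\omega)&=J\partial_\vartheta+\Big(\frac{k}{\sin\vartheta}+a\omega\sin\vartheta\Big)\sigma_1-am\cos\vartheta\:\sigma_3\;=:\;\A_0+\omega\A_1\:.
\end{align*}
Here $k=i\partial_\varphi\in\Z+\frac12$, and a factor $\sqrt{\sin\vartheta}$ has been absorbed into the spinor. Invariantly, $\A(\omega)$ is the Dirac operator of $S^2$ plus smooth terms of order zero. Smoothness and pointwise norms always refer to the spinor bundle of $S^2$. Up to a smooth, invertible, time-independent matrix factor, a Dirac wave is a solution of
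\begin{equation} \label{dirac}
iB\,\partial_t\Psi=H_0\Psi\:,\qquad H_0=h(k,\A_0)\:,\qquad B=1-f\,\sigma_1\otimes\A_1
\end{equation}
on $\R_t\times\R_u\times S^2$. Since $\|f\A_1\|\le1/\sqrt2$, the operator $H=B^{-1}H_0$ is self-adjoint for the scalar product $\langle\cdot,B\,\cdot\rangle_{L^2}$.

Fix a compact interval $I\subset\R$ of positive length. Let $\mathcal D_I$ be the Fr\'echet space of smooth initial data $\Psi_0$ supported in $I\times S^2$, and put $|\Psi(t)|_I=\sup_{I\times S^2}|\Psi(t)|$.

\begin{Thm} \label{main}
Assume~\eqref{attr}. There are constants $C$ and $N$ such that the following holds for the solutions of~\eqref{dirac} with data $\Psi_0\in\mathcal D_I$.
\begin{itemize}
\item[{\bf (A)}] For all $t\ge1$,
\[ |\Psi(t)|_I\;\le\;C\,t^{-\frac56+\frac1{25}}\,\|\Psi_0\|_{C^N}\:. \]
If the exponent pair conjecture is true, $\frac1{25}$ can be replaced by any $\varepsilon>0$, with $C$ and $N$ depending on $\varepsilon$.
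\item[{\bf (B)}] For all $T\ge1$,
\[ \Big(\frac1T\int_T^{2T}|\Psi(t)|_I^2\,dt\Big)^{\frac12}\;\le\;C\,T^{-\frac56}\,\|\Psi_0\|_{C^N}\:. \]
For each $\Psi_0$ outside a proper closed subspace of $\mathcal D_I$, the left side is also bounded below by a positive multiple of $T^{-5/6}$ for large $T$.
\item[{\bf (C)}] For all $\Psi_0$ in a dense $G_\delta$ subset of $\mathcal D_I$,
\[ \limsup_{t\to\infty}\;t^{\frac56}\,|\Psi(t)|_I\;=\;\infty\:. \]
\end{itemize}
\end{Thm}

Thus some loss in (A) is unavoidable, although we do not claim that $\frac1{25}$ is optimal.

The main idea is to continue the radial equation to negative $r$, where gravity is repulsive. The solution which decays there depends smoothly on the frequency $\omega$ across the threshold $\omega=m$, and the physical solution can be expressed through it by an exact formula. This isolates all almost bound states in one explicit factor. The use of exponent pairs for summing over these states is due to~\cite{SV}.

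Throughout, $c,C,N$ and the constants in $\lesssim$ may depend on $M,a,Q,m,\ch,I$ and on an integer $P\ge2$ which is fixed in Section~\ref{sec6}. We set
\[ \Lambda=2+|\omega|+|\lambda|\:. \]
The symbol $\partial$ denotes $\partial_\omega$ or $\partial_\lambda$, taken at fixed $r$ and $k$. A function is called {\em tempered} if it and its $\partial$-derivatives up to order $P$ are $O(\Lambda^N)$.

\section{Reduction to the Radial Equation}

We denote the eigenvalues and normalized eigenfunctions of $\A(\omega)$, $\omega\in\R$, by $\lambda_n(\omega)$ and $Y_n(\omega)$, where the label $n$ includes $k$. For fixed $k$ both poles are in the limit point case, so the eigenvalues are simple and analytic in $\omega$. Let $\Pi_n(\omega)$ be the projection onto $Y_n(\omega)$.

\begin{Lemma} \label{lemang}
With $\lambda=\lambda_n(\omega)$, we have $|\lambda_n'|\le|a|$ and $|k|\lesssim\Lambda$. The number of modes with $\Lambda\le x$ is $O(x^2)$. For $|\omega|\le2m$, the derivatives of $\lambda_n$ and $\Pi_n$ up to order $P$ are $O(e^{C\Lambda})$.
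\end{Lemma}
\begin{proof}
If $a=0$, the eigenvalues are $\pm(|k|+\frac12+j)$ with $j=0,1,\ldots$. The terms containing $a$ have norm at most $|a|(m+|\omega|)$, and $\|\A_1\|=|a|$. This gives all claims but the last. For that, it suffices by analytic perturbation theory to show that for fixed $k$ the gaps are $\gtrsim e^{-C\Lambda}$.

For real $\lambda$, let $Y$ be the real solution of $\A Y=\lambda Y$ which is square integrable at $\vartheta=0$. For $\vartheta\le\vartheta_0:=c|k|/\Lambda$ the term $k/\sin\vartheta$ dominates. There $Y$ stays in an invariant cone around the growing direction, and $|Y|$ increases. On $[\vartheta_0,\frac\pi2]$ the variation of $\log|Y|$ is $\lesssim1+|k|\log(2/\vartheta_0)\lesssim\Lambda$. Hence the Pr\"ufer angle of $Y(\frac\pi2)$ turns with $\lambda$ at the speed
\[ |Y(\tfrac\pi2)|^{-2}\int_0^{\pi/2}|Y|^2\,d\vartheta\;\lesssim\;e^{C\Lambda}\:. \]
The solution starting from the other pole turns in the opposite direction and obeys the same bound. Between consecutive eigenvalues the difference of the two angles changes by $\pi$.
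\end{proof}

Put $K=\omega(r^2+a^2)+ak+\ch Qr$ and $\Omega=K/(r^2+a^2)$. For $X=(p,q)$, the equation $hX=\omega X$ reads
\begin{equation} \label{radu}
\frac{dX}{du}=\Omega JX+f\begin{pmatrix}-\lambda&mr\\ mr&\lambda\end{pmatrix}X\:.
\end{equation}
In the variable $r$ it becomes
\begin{equation} \label{radr}
p'=-\ell p+(\mu+E)\,q\:,\qquad q'=(\mu-E)\,p+\ell q\:,
\end{equation}
where $E=K/\Delta$, $\mu=mr/\sqrt\Delta$ and $\ell=\lambda/\sqrt\Delta$. The Wronskian $[X,\tilde X]=p\tilde q-q\tilde p$ is constant. The flux $\J(X)=\im(\bar pq)$ satisfies $d\J/du=-\im\omega\,|X|^2$ for real $\lambda$.

Since $f$ decays exponentially as $u\to-\infty$, Volterra iteration yields for small $|\im\omega|$ a solution with
\begin{equation} \label{XH}
X^H=e^{-i\int_0^u\Omega}\,\big((1,-i)+O(\Lambda f)\big)\qquad\text{for } u\le0,\ \Lambda f\le1\:.
\end{equation}
It is holomorphic in $(\omega,\lambda)$. By the inequalities of Gronwall and Cauchy, $X^H$ and its $\partial$-derivatives are $O(e^{C\Lambda})$ on $I$. For real parameters $\J(X^H)=-1$, and so $|X^H|\ge1$.

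With the branch $\sqrt\Delta\sim r$, the coefficients of~\eqref{radr} are holomorphic for $|r|>r_+$ and real on both halves of the real axis. Let
\[ \kappa^2=m^2-\omega^2\neq0\:,\qquad\alpha=(2\omega^2-m^2)M+\omega\,\ch Q\:. \]
We recall the following fact on irregular singular points~\cite{W}. For either root $\kappa$, there is a solution which decays along the ray $\kappa r<0$. It depends holomorphically on the parameters and satisfies
\begin{equation} \label{asy}
X=e^{\kappa r}\,r^{-\alpha/\kappa}\,\big((\omega+m,\kappa)+O(1/r)\big)
\end{equation}
in all directions which make an angle less than $3\pi/2$ with that ray. Let $X^\infty$ be the solution which decays as $r\to+\infty$ for $\im\omega>0$, extended by continuity to real $\omega\neq\pm m$. Then $\J(X^\infty)\ge0$.

To any solution $X$ independent of $X^H$ we associate the kernel
\[ G_X(u,u')=\frac{X^H(u)\,X(u')^T}{[X,X^H]}\quad(u<u')\:,\qquad G_X(u',u)=G_X(u,u')^T\:. \]
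The Green's function of $h-\omega$ is $G=G_{X^\infty}$. For real $\omega$ we regard $\rho(\omega,k,\lambda)=\frac1\pi\im G$ as an operator on $L^2(I;\C^2)$. The next lemma is a form of the integral representation of~\cite{FKSY1}.

\begin{Lemma} \label{lemrep}
Let $\Psi_0\in\mathcal D_I$ and $\Phi=B\Psi_0$. Then, weakly on $I\times S^2$,
\begin{equation} \label{rep}
\Psi(t)=\int_\R e^{-i\omega t}\,\sum_n\rho\big(\omega,k,\lambda_n(\omega)\big)\,\Pi_n(\omega)\Phi\;d\omega\:.
\end{equation}
\end{Lemma}
\begin{proof}
For real $\omega$ and $\varepsilon>0$, the operator
\[ \mathcal R_\varepsilon=(H_0-\omega B-i\varepsilon)^{-1}=\big(h(k,\A(\omega))-\omega-i\varepsilon\big)^{-1} \]
commutes with $\A(\omega)$. Consider the positive measure
\[ \frac1\pi\im\langle\Phi,\mathcal R_\varepsilon\Phi\rangle\,d\omega=\frac\varepsilon\pi\,\|\mathcal R_\varepsilon\Phi\|^2\,d\omega\:. \]
Its Fourier transform at $t\ge0$ is $\langle\Phi,e^{-it(H-i\varepsilon B^{-1})}\Psi_0\rangle$. So it has mass $\langle\Phi,B^{-1}\Phi\rangle$ and converges weakly to the spectral measure of $\Psi_0$ as $\varepsilon\searrow0$.

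The density of each single mode converges almost everywhere. It does so locally boundedly, because at a fixed point $\J(X^H)$ stays negative and away from zero, while $\J(X^\infty)\ge0$. On a bounded $\omega$-interval, the modes with $|\lambda_n|>x$ carry mass at most
\[ \frac{\varepsilon}{\pi x^2}\int\|\mathcal R_\varepsilon(\A_0+\omega\A_1)\Phi\|^2\,d\omega\;\lesssim\;\frac{\|\A_0\Phi\|^2+\|\A_1\Phi\|^2}{x^2}\:, \]
uniformly in $\varepsilon$. The limit may thus be taken mode by mode, and polarization gives~\eqref{rep}.
\end{proof}

Exchanging $p$ and $q$ reverses the signs of $\omega,k,\ch$ and $\lambda$. We therefore study $G$ only for $\omega\ge0$. We also assume $|k|\le C_0\Lambda$, with $C_0$ so large that this covers all points within distance two of the curves $(\omega,\lambda_n(\omega))$.

\section{Estimates across the Potential Barrier}

We shall use constants $C_1$, $\delta^{-1}$, $R$, $L$, $R'$, $\Lambda_0$, $\Lambda_1$, each chosen large in terms of the preceding ones, with $r<R$ on $I$. We distinguish three parameter regions, and in two of them we define a matching radius $r_1$:
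\begin{itemize}
\item[(a)] $\Lambda\le\Lambda_0$.
\item[(b)] $\Lambda\ge\Lambda_0$ and $|\lambda|\le L(m+\omega)$. Here $\omega$ is large, and $r_1=R'$.
\item[(c)] $\Lambda\ge\Lambda_0$ and $|\lambda|\ge L(m+\omega)$. Here $|\lambda|\ge\Lambda/2$, and $r_1=\delta|\lambda|/(m+\omega)$.
\end{itemize}
Let $u_+=u(r_1)$, and define $u_-$ near the horizon by $f(u_-)=\Lambda^{-2}$. These points are held fixed when we differentiate or perturb the parameters.

\begin{Lemma} \label{lembar}
Let $X$ be the solution with $X=(1,y)$ at $r_1$, and set $d=[X,X^H]$. In region {\rm(b)} assume $|y-i|\le\frac12$. In region {\rm(c)} assume
\[ \im y\ge0\:,\qquad|y|\lesssim1\:,\qquad|y|^{\sgn\lambda}\le\tfrac12\:. \]
Then, on the complex polydisk of radius $\Lambda^{-N}$ around $(\omega,\lambda,y)$, the function $d$ has no zeros and $|G_X|\le\Lambda^N$ on $[u_-,u_+]^2$.
\end{Lemma}
\begin{proof}
Let $\tilde X$ solve~\eqref{radu} on $[u_-,u_+]$ with a source term of $L^1$-norm at most one. Let it be parallel to $X^H$ at $u_-$ and to $(1,y)$ at $u_+$. It suffices to prove that $S:=\sup|\tilde X|$ is bounded by a power of $\Lambda$ at the center of the polydisk. Indeed, changes of the boundary conditions can be absorbed into the equation by a transformation close to the identity, and a Neumann series then covers the polydisk.

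The flux changes by $O(S)$ over the interval. It is $\le-\frac14|\tilde X|^2$ at $u_-$ by~\eqref{XH}, and it is non-negative at $u_+$. Therefore
\begin{equation} \label{ends}
|\tilde X(u_-)|^2\lesssim S\:,\qquad\text{and in region (b) also}\quad|\tilde X(u_+)|^2\lesssim S\:.
\end{equation}
Put $W=f\sqrt{\lambda^2+m^2r^2}$. If $\lambda$ is bounded, then $\int W\,du\lesssim1$, and Gronwall's inequality finishes the proof. So let $|\lambda|$ be large. A rotation of $\R^2$ brings~\eqref{radu} into the form
\[ \frac{d\hat p}{du}=(W+\hat\Omega)\,\hat q\:,\qquad\frac{d\hat q}{du}=(W-\hat\Omega)\,\hat p\:,\qquad|\hat\Omega-\Omega|=\frac12\,\Big|\frac{d}{du}\arg(mr+i\lambda)\Big|\:. \]
For $r\le R'$ we have $|\hat\Omega-\Omega|\le\varepsilon W/2$ with $\varepsilon=C\lambda^{-2}\le\frac14$. In region (c), on $R\le r\le r_1$, we have $|\Omega|/W\lesssim\delta+1/R$, and thus $|\Omega|,|\hat\Omega|\le W/2$.

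We claim that the barrier $\mathfrak B=\{u\in[u_-,u_+]:|\Omega|\le(1-\varepsilon)W\}$ is an interval or empty. It is the set where the quartic polynomial
\[ K^2-(1-\varepsilon)^2\,\Delta\,(\lambda^2+m^2r^2) \]
is non-positive. For $\omega\ge2m$ we count roots, as one does for geodesics~\cite{Wi}. The quartic is non-negative at $r_+$ and positive at infinity, so two components would require four roots in $[r_+,\infty)$. But the sum of the roots is at most $2\omega|\ch Q|/(\omega^2-m^2)<4M/3$. For $\omega\le2m$ we are in region (c). The derivative of the quartic on $[r_+,R]$ is then $-(1-\varepsilon)^2\Delta'\lambda^2+O(\Lambda)<0$, and $[R,r_1]$ belongs to the barrier. This proves the claim.

On each component of the complement of $\mathfrak B$ we have $|\hat\Omega|\ge(1-2\varepsilon)W$. Say $\hat\Omega>0$; otherwise exchange $\hat p$ and $\hat q$. Set
\[ U=\frac{\hat\Omega-W}{\hat\Omega+W}\ge-2\varepsilon\:,\qquad\hat U=\max(U,\varepsilon)\:,\qquad\mathcal E=|\hat q|^2+\hat U|\hat p|^2\:. \]
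Where $\hat U\ne U$ we have $\hat\Omega\le2W$. Homogeneous solutions therefore satisfy
\[ \Big|\frac{d}{du}\log\mathcal E\Big|\;\le\;\Big|\frac{d}{du}\log\hat U\Big|+C\sqrt\varepsilon\,W\:. \]
The last term has a bounded integral. Since $(\hat\Omega/W)^2$ is a rational function of $r$ of bounded degree, $U$ has a bounded number of intervals of monotonicity, and the total variation of $\log\hat U$ is $O(\log\Lambda)$. This is a total variation estimate in the manner of~\cite[Section~4]{FS}, and it bounds the propagator by $\Lambda^N$. In region (c) we have $u_+\in\mathfrak B$. So in both regions~\eqref{ends} gives $|\tilde X|^2\le\Lambda^N(S+1)$ outside $\mathfrak B$ and at its left endpoint.

On $\mathfrak B$ we use $\mathcal T=2\re(\bar{\hat p}\hat q)$. Apart from the source, it obeys
\[ \frac{d\mathcal T}{du}\;\ge\;2(W-|\hat\Omega|)\,|\tilde X|^2\;\gtrsim\;\Lambda^{-4}|\tilde X|^2\:. \]
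In region (b), $\tilde X$ is controlled at both endpoints of $\mathfrak B$. In region (c), $\mathcal T(u_+)$ is a non-negative multiple of $\lambda(|y|^2-1)+2mr_1\re y$, which is negative because $mr_1\le\delta|\lambda|$. In both cases $\int_{\mathfrak B}|\tilde X|^2\le\Lambda^N(S+1)$. The differential equation turns this into a bound for the supremum. Hence $S^2\le\Lambda^N(S+1)$.
\end{proof}

Note that $X^H(u_+)/d$ is a column of $G_X$, so it is bounded by $\Lambda^N$ as well. Gronwall's inequality gives $\big|\log|X^H(u_+)|\big|\lesssim\Lambda^2$, and hence $\big|\log|d|\big|\lesssim\Lambda^2$ on the polydisk. Consequently, on half the polydisk,
\begin{equation} \label{logd}
\text{the derivatives of $G_X$, of $X^H(u_+)/d$ and of $\log d$ are $O(\Lambda^N)$.}
\end{equation}

\section{Invariant Disk Estimates along Complex Paths}

We turn to the region $|r|\ge r_1$. Put $g=\mu+E$. By~\eqref{radr}, the functions $y=q/p$ and $w=rp'/p=r(gy-\ell)$ satisfy the Riccati equations
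\begin{align}
y'&=\mu-E+2\ell y-gy^2\:, \label{ricy}\\
rw'&=V+bw-w^2\:, \label{ricw}
\end{align}
where $b=1+rg'/g$ and $V=r^2(\ell^2+\mu^2-E^2-\ell'+\ell g'/g)$. Consider $|r|\ge r_1/2$ in region (c), or large $|r|$ in region (a). There $g/(m+\omega)$ is close to one, $b$ and $\partial b$ are bounded, and
\begin{equation} \label{Vexp}
\boxed{\quad V=\lambda^2-2\alpha r+(m^2-\omega^2)\,r^2+O\big(\Lambda^2/|r|+(m+\omega)\Lambda\big)\:.\quad}
\end{equation}
In region (c) the error is $O(\lambda^2/(\delta L))$. By~\eqref{attr}, we have $\alpha\gtrsim(m+\omega)^2$ for $\omega\ge m$ and also slightly below $m$.

\begin{Lemma} \label{lemdisk}
Consider a path $r(s)$, parametrized by $s=\log|r|\ge s_0$, with $|\frac{d}{ds}\arg r|\le1$. Suppose that along the path, locally uniformly in $(\omega,\lambda)$,
\[ |V|\ge V_0\:,\qquad|b|+|rV'/V|\lesssim1\:,\qquad\re\big(\sqrt V\,\dot r/r\big)\ge\tfrac13|\sqrt V|\:, \]
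and that $V$, $b$ and their $\partial$-derivatives are $O(\Lambda^2|r|^2)$. If $V_0$ is large enough, then~\eqref{ricw} has exactly one solution with
\[ |w+\sqrt V|\;\le\;C\,V_0^{-1/2}\,|\sqrt V| \]
on the whole path. Its $\partial$-derivatives up to order $P$ are bounded by powers of $\Lambda|r|$, and
\begin{equation} \label{dw}
|\partial w(s_0)|\;\lesssim\;\int_{s_0}^\infty\big(|\partial V|+|\partial b|\,|\sqrt V|\big)\,e^{-\sqrt{V_0}\,(s-s_0)/3}\,ds\:.
\end{equation}
\end{Lemma}
\begin{proof}
Writing $w=-\sqrt V(1+z)$, we find
\[ \dot z=\frac{\dot r}{r}\Big[\sqrt V\,(2z+z^2)+\Big(b-\frac{rV'}{2V}\Big)(1+z)\Big]\:. \]
On the circle $|z|=CV_0^{-1/2}$ this gives $\frac{d}{ds}|z|>0$. So the disk is invariant for decreasing $s$. The difference of two solutions $w_1,w_2$ in the disk obeys a linear equation with coefficient $(b-w_1-w_2)\dot r/r$, whose real part is at least $\sqrt{V_0}/3$. This proves uniqueness, and it shows that the solutions starting from $z=0$ at $s=s_1$ converge as $s_1\to\infty$.

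The $\partial$-derivatives of these solutions obey linear equations with coefficient $(b-2w)\dot r/r$. The sources are polynomials in derivatives of $V$ and $b$ and in lower derivatives of $w$; at first order the source is $(\partial V+w\,\partial b)\dot r/r$. Duhamel's formula and induction give bounds up to order $P+1$ which are uniform in $s_1$, and we pass to the limit.
\end{proof}

For $\omega$ above or near $m$, we let $Z$ be the solution which decays along the ray $\arg r=3\pi/4$, continued to $0\le\arg r\le\pi$. For $\omega>m$ it is a multiple of $X^\infty$ by~\eqref{asy}. Its existence at $\omega=m$ is part of the next lemma. We put $r_2=\delta\lambda^2$.

\begin{Lemma} \label{lemfar}
\begin{itemize}
\item[(i)] In regions {\rm(b)} and {\rm(c)}, let $\omega>m$ or $\lambda^2(m-\omega)\ge C_1/2$. Then the value $y(r_1)$ of $X^\infty$ is tempered and satisfies the assumptions of Lemma~\ref{lembar}.
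\item[(ii)] The solution $Z$ is $C^P$ in $(\omega,\lambda)$ across $\omega=m$, and $\J(Z)>0$ at $\omega=m$.
\item[(iii)] In region {\rm(c)}, let $\lambda^2|m-\omega|\le2C_1$, and form $w$ and $y$ from $Z$. Then $w$ is tempered on the upper semicircle $|r|=r_1$, where $|\partial w|\lesssim\Lambda$, and on $[r_1,r_2]$, where $\re w\le-|\lambda|/2$. Moreover $|y(r_1)|\lesssim1$ and $|y(r_1)|^{\sgn\lambda}\le\frac14$. At $\omega=m$ we have $\im y(r_2)\ge e^{-C\Lambda}$.
\end{itemize}
\end{Lemma}
\begin{proof}
In region (b) we use~\eqref{ricy} on the half line $r=R'+is$, $s\ge0$. For $z=y-i$ it reads $\dot z=2\omega z-i\omega z^2$, up to an error which is a small multiple of $\omega$ for $|z|\le1$. Thus the disk $|z|\le\frac12$ is invariant and contracted for decreasing $s$. This remains true if $\omega$ and $\lambda$ are changed by complex numbers of modulus at most one. The solution which stays in the disk has exponentially decaying $p$, so it is $X^\infty$. Cauchy's inequality gives (i) in this region.

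In the other regions we apply Lemma~\ref{lemdisk}. On each path below, $|V|$ is comparable to the sum of the moduli of the three main terms in~\eqref{Vexp}, and so $|rV'|\lesssim|V|$.

If $\lambda^2(m-\omega)\ge C_1/2$ in region (c), we take the real half line $r\ge r_1$. On it, $V\ge\frac12(\lambda^2+\kappa^2r^2)$.

For $Z$ we use the ray $\arg r=3\pi/4$. There $r^2$ is purely imaginary, and therefore
\[ \re V\;\gtrsim\;\lambda^2+\alpha|r| \]
on both sides of the threshold. This gives the regularity in (ii), also in region (a). We join other points to the ray by spirals with $\frac{d}{ds}\arg r=\pm1$. In region (c), if the spiral starts on the semicircle $|r|=r_1$, or on $[r_1,r_2]$ in the situation of (iii), then $V=\lambda^2(1+O(\delta))$ along it. So Lemma~\ref{lemdisk} applies with $V_0=\lambda^2/2$. In the situation of (iii) we have $|\partial V|+|\sqrt V|\lesssim|r|^2$, and~\eqref{dw} gives $|\partial w|\lesssim r_1^2/|\lambda|\lesssim\Lambda$ on the semicircle.

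At $r=r_1$ we have $V=(r\ell)^2(1+O(\delta^2))$, while $rg$ is close to $\delta|\lambda|$. Hence $y=(w+r\ell)/(rg)$ is $O(\delta)$ if $\lambda>0$, and its modulus is comparable to $1/\delta$ if $\lambda<0$. Since $\J(X^\infty)\ge0$, this completes (i).

Finally let $\omega=m$, and start the spiral at $r_3=\Lambda^2/\delta$. Along it $V=-2\alpha r\,(1+O(\delta))$, and the argument of $\sqrt V\dot r/r$ lies in $[-\frac\pi4,\frac\pi8]$ up to a small error. The lemma shows that $w(r_3)/\sqrt{2\alpha r_3}$ is close to $i$. Thus $\J(Z)\gtrsim\Lambda^{-N}|Z(r_3)|^2$, which completes (ii). In region (c), the system for $(p,\sqrt r\,q)$ has coefficients $O(r^{-1/2}+\Lambda/r)$ on $[r_2,r_3]$. Hence $|Z(r_2)|\le e^{C\Lambda}|Z(r_3)|$, and the bound for $\im y(r_2)=\J(Z)/|p(r_2)|^2$ follows.
\end{proof}

\section{The Green's Function near the Threshold}

Let $\omega<m$ be near $m$, take $\kappa>0$, and set $\tau=m-\omega$. The effective principal quantum number is
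\begin{equation} \label{nu}
\nu=\frac\alpha\kappa=\frac{\nu_0}{\sqrt\tau}\,\big(1+O(\tau)\big)\:,\qquad\nu_0>0\:,
\end{equation}
where the bracket is analytic in $\tau$. By~\eqref{asy}, $Z$ decays along the negative real axis, where the equation is real. We normalize it to be real there. On the positive axis we define
\[ D=[Z,X^H]\:,\qquad\Gamma=\frac{[\bar Z,X^H]}{D}\:,\qquad\eta=1-|\Gamma|^2\:,\qquad\zeta=e^{2\pi i\nu}\:. \]

\begin{Lemma} \label{lemexact}
If $D\neq0$, then $\eta=4\J(Z)/|D|^2$. If moreover $\Gamma\zeta\neq1$, then
\begin{equation} \label{exact}
\boxed{\quad G(u,u')=G_Z(u,u')+\frac i2\,\frac{\bar D}{D}\;\frac{\eta\,\zeta}{1-\Gamma\zeta}\;X^H(u)\,X^H(u')^T\:.\quad}
\end{equation}
\end{Lemma}
\begin{proof}
The first claim follows from $[X,\bar X]=-2i\J(X)$ and the identity
\[ |[Z,X^H]|^2-|[\bar Z,X^H]|^2=[Z,\bar Z]\,[X^H,\overline{X^H}]\:. \]
By~\eqref{asy} and our normalization, $Z=e^{\kappa r}(e^{-i\pi}r)^{-\nu}(v+O(1/r))$ for $0\le\arg r\le\pi$, with a real vector $v$. On the positive axis, the growing term therefore cancels in $\im(e^{-i\pi\nu}Z)$. So $Z-\zeta\bar Z$ is a multiple of $X^\infty$. It is non-zero, because its Wronskian with $X^H$ is $D(1-\Gamma\zeta)$. The solution
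\[ \frac{Z-\zeta\bar Z}{D(1-\Gamma\zeta)}-\frac ZD \]
has zero Wronskian with $X^H$ and is thus a multiple of $X^H$. Taking the Wronskian with $Z$, we find the factor $2i\J(Z)\,\zeta/(D^2(1-\Gamma\zeta))$.
\end{proof}

Formulas of this type are familiar from quantum defect theory~\cite{Se}. The term $\eta\Gamma^{j-1}\zeta^j$ of the geometric series describes a particle which returns after $j$ Kepler orbits, and $\eta$ is the probability of absorption per orbit. We need bounds which are uniform in the mode. In what follows,
\[ \eta_*=\Lambda^{-c\Lambda} \]
with a small $c>0$, which may decrease from line to line.

\begin{Lemma} \label{lemunif}
In region {\rm(c)}, let $0\le\lambda^2\tau\le2C_1$. Then $D\neq0$, the functions $G_Z|_{I\times I}$, $\Gamma$ and $\bar D/D$ are tempered, and
\begin{gather}
|\eta|+|\partial\eta|\le\eta_*\:,\qquad|\partial\arg\Gamma|\lesssim\Lambda\:, \label{eta1}\\
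\eta>0\quad\text{and}\quad|\partial\eta|\le e^{C\Lambda}\,\eta\qquad\text{for }\tau\le e^{-C\Lambda}\:. \label{eta2}
\end{gather}
\end{Lemma}
\begin{proof}
We normalize $Z=(p,q)$ by $p(-r_1)=1$ and use Lemma~\ref{lemfar}~(iii). Conservation of flux gives
\[ \im y(r_1)=\im y(r_2)\;\exp\Big(2\int_{r_1}^{r_2}\re w\,\frac{dr}{r}\Big)\:. \]
The exponent is tempered, and the exponential is at most $(r_1/r_2)^{|\lambda|}\le\eta_*$. Thus $\im y(r_1)$ and its derivatives are at most $\eta_*$. In particular, $y(r_1)$ lies well inside the polydisk of Lemma~\ref{lembar} centered at $\re y(r_1)$. We have
\[ D=p(r_1)\,d\:,\qquad\Gamma=\frac{\overline{p(r_1)}}{p(r_1)}\,\Big(1-2i\im y(r_1)\,\big[(0,1),X^H(u_+)/d\big]\Big)\:,\qquad\eta=\frac{4\im y(r_1)}{|d|^2}\:. \]
Here $\log p(r_1)$ is the integral of $w\,dr/r$ over the semicircle. It is therefore tempered, with first derivatives $O(\Lambda)$. Also $|d|\ge\Lambda^{-N}$, since $|X^H|\ge1$. Together with~\eqref{logd}, this proves everything up to~\eqref{eta1}.

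The formulas also show that $\eta/\im y(r_2)$ is positive, with logarithmic derivatives $O(\Lambda^N)$. Now $\im y(r_2)$ is tempered and at least $e^{-C\Lambda}$ at $\tau=0$. After enlarging $C$ we obtain~\eqref{eta2}.
\end{proof}

Choose $\chi\in C_0^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. For $\omega\ge0$ we split
\[ G=G^\sm+G^\osc\:,\qquad G^\osc=\chi\big((\lambda^2+\Lambda_1^2)\,\tau/C_1\big)\,(G-G_Z)\:. \]
Note that $G^\osc=0$ for $\omega>m$.

\begin{Lemma} \label{lemsm}
On $I\times I$, the kernel $G^\sm$ is continuous across $\omega=m$ and tempered.
\end{Lemma}
\begin{proof}
For large $\Lambda$ this follows from Lemmas~\ref{lembar}, \ref{lemfar} and~\ref{lemunif}. For bounded $\Lambda$ there are finitely many $k$, and we use compactness. Away from the threshold, $[X^\infty,X^H]\neq0$ because of the signs of the fluxes. At the threshold, $D\neq0$ by Lemma~\ref{lemfar}~(ii). For large $\Lambda_1$ this persists on the support of the cutoff.
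\end{proof}

\section{Summation over the Modes and the Decay Rates} \label{sec6}

We recall the notion of an {\em exponent pair} $(\mathsf k,\mathsf l)$ from~\cite[Chapter~3]{GK}, in the special case needed here. For such a pair there are $P$ and $\varepsilon_0>0$ with the following property. Let $\phi$ be a real function on an interval $\mathcal I\subset[x_0,2x_0]$, and let $\beta>0$. Suppose that the derivatives of $\phi'$ of orders $0,\ldots,P-1$ agree with those of $\beta x^{-3}$ up to a relative error less than $\varepsilon_0$. Then
\begin{equation} \label{pair}
\Big|\sum_{j\in\mathcal I\cap\Z}e^{2\pi i\phi(j)}\Big|\;\lesssim\;(\beta x_0^{-3})^{\mathsf k}\,x_0^{\mathsf l}+x_0^3/\beta\:.
\end{equation}
We fix a pair, and with it $P$, and set $\varrho=\max(\mathsf k,\mathsf l/3)$.

Bourgain~\cite{Bo} showed that $(\frac{13}{84},\frac{55}{84})$ is a limit of exponent pairs. The van der Corput processes $A$ and $B$, in this order, turn it into $(\frac{55}{194},\frac{110}{194})$. The exponent pairs form a convex set, and combining these two points with weights $\frac35$ and $\frac25$ gives
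\begin{equation} \label{varrho}
\varrho<0.2066<\tfrac16+\tfrac1{25}\:.
\end{equation}
The exponent pair conjecture asserts that $(0,\frac12)$ is a limit of exponent pairs. It would allow $\varrho$ arbitrarily close to $\frac16$.

The contribution of one mode is modeled on the function
\[ \mathfrak b(\gamma,\Theta)=\frac{(1-|\gamma|^2)\,e^{i\Theta}}{1-\gamma e^{i\Theta}}\:. \]

\begin{Lemma} \label{lemosc}
Let $\sM\ge1$ and $\tau_*=c/\sM$, with $c$ sufficiently small. On $[m-\tau_*,m]$, let $A$ be a function with values in a Hilbert space, $\gamma$ a complex function and $\psi$ a real function. Assume that $A(m-\tau_*)=0$, $|\gamma|<1$ and
\[ |A|+|A'|\lesssim\sM^2\:,\qquad|\gamma'|\le\sM\,(1-|\gamma|^2)\:,\qquad|\psi^{(l)}|\le\sM\quad(1\le l\le P)\:. \]
Set $\eta_0=1-|\gamma(m)|^2$ and $F=A\,\mathfrak b(\gamma,2\pi\nu+\psi)$, extended by zero. Then $\hat F(t)=\int e^{-i\omega t}F\,d\omega$ satisfies, for $|t|,T\ge2$,
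\begin{align}
|\hat F(t)|&\lesssim\sM^C\min\big(\eta_0^{1/2},\;|t|^{-1+\varrho}\log|t|\big)\:, \label{pw}\\
\int_{T\le|t|\le2T}|\hat F(t)|^2\,dt&\lesssim\sM^C\,\eta_0^{1/3}\,T^{-2/3}\:. \label{ms}
\end{align}
\end{Lemma}
\begin{proof}
We suppress powers of $\sM$. The variation of $\gamma$ is $O(c\eta_0)$. So $1-|\gamma|^2$ and $|1-\gamma e^{i\Theta}|$ are comparable to their values with $\gamma_0=\gamma(m)$ in place of $\gamma$. We may assume $0\le\psi(m)<2\pi$, and we use $x=\nu+\psi/2\pi$ as the variable. By~\eqref{nu}, the function $x\sqrt\tau/\nu_0-1$ and its first $P$ derivatives with respect to $\log\tau$ tend to zero with $c$. Hence $x$ is large, and $\tau(x)$ and its first $P$ derivatives agree with those of $\nu_0^2x^{-2}$ up to a small relative error.

We have $|\mathfrak b|\le2$, $|\nabla_\gamma\mathfrak b|\lesssim\eta_0^{-1}$ and
\[ |\partial_\Theta\mathfrak b|+\eta_0^{-1}|\mathfrak b|^2\;\lesssim\;\mathcal P(x):=\frac{\eta_0}{|1-\gamma_0e^{2\pi ix}|^2}\:. \]
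The Poisson kernel $\mathcal P$ is $O(\eta_0^{-1})$ and has integral one over a period. Summing over the periods, we get for every $\tau_1>0$
\[ \int_{\tau\le\tau_1}|F|^2\,d\omega\lesssim\eta_0\tau_1\:,\qquad\int_{\tau\ge\tau_1}|F'|^2\,d\omega\lesssim\eta_0^{-1}\tau_1^{-2}\:. \]
The first inequality gives $|\hat F|\lesssim\eta_0^{1/2}$. With $\tau_1=(\eta_0T)^{-2/3}\ge1/T$, the two together give
\[ \int|F(\omega+1/T)-F(\omega)|^2\,d\omega\;\lesssim\;\eta_0^{1/3}\,T^{-2/3}\:. \]
Plancherel's theorem yields~\eqref{ms}.

For the second bound in~\eqref{pw} we cut the integral at $x_1=C|t|^{1/3}$, chosen such that $|t\,d\omega/dx|\le\pi$ for $x\ge x_1$. On this part we expand $\mathfrak b=(1-|\gamma|^2)\sum_{j\ge1}\gamma^{j-1}e^{2\pi ijx}$. The phase $2\pi jx-t\omega$ has a monotone derivative of size at least $\pi j$. One integration by parts bounds the contribution by
\[ x_1^{-3}\,\sum_{j\ge1}j^{-1}\,\eta_0\,(1+j\eta_0)\,(1-\eta_0/4)^j\;\lesssim\;|t|^{-1}\:. \]
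For $x\le x_1$ we integrate $e^{-i\omega t}$ by parts. The boundary term and the terms with $A'$ or $\gamma'$ are $O(|t|^{-1})$. What remains is a constant multiple of
\[ \frac1t\int_0^1\sum_j\big(A\,\partial_\Theta\mathfrak b\big)\big|_{x=j+\theta}\;e^{-it\omega(j+\theta)}\,d\theta\:. \]
For fixed $\theta$, the supremum and the variation in $j$ of the amplitude are $O(\mathcal P(\theta))$. We sum by parts and apply~\eqref{pair} with $\phi(j)=|t|\,\omega(j+\theta)/2\pi$ on dyadic blocks. Each of the $O(\log|t|)$ blocks with $x_0\le x_1$ gives $O(|t|^{\mathsf k}x_0^{\mathsf l-3\mathsf k}+1)=O(|t|^\varrho)$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{main}]
It suffices to estimate the norm in $L^2(I\times S^2)$, for arbitrary $I$ and large times. Indeed, these estimates then apply to all derivatives of $\Psi$ with respect to $t$ and $\varphi$. As $-J\partial_u+f\sigma_1\otimes\A_0$ is elliptic, \eqref{dirac} and the Sobolev inequality give the supremum on a smaller interval. In~\eqref{rep} we split $\rho=\rho^\sm+\rho^\osc$ as above, and symmetrically for $\omega\le0$.

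{\em The smooth part.} Put $F(\omega)=\rho^\sm(\omega,k,\A(\omega))\Phi$. Let $|\tilde\omega-\omega|\le1$ and $\lambda=\lambda_n(\omega)$, and let $\tilde\lambda$ be any eigenvalue of $\tilde\A=\A(\tilde\omega)$ with the same $k$. Lemma~\ref{lemsm} gives
\[ \|\rho^\sm(\tilde\omega,k,\tilde\lambda)-\rho^\sm(\omega,k,\lambda)\|\lesssim(\Lambda+|\tilde\lambda|)^N\big(|\tilde\omega-\omega|+|\tilde\lambda-\lambda|\big)\:. \]
Moreover $(\tilde\A-\lambda)Y_n=(\tilde\omega-\omega)\A_1Y_n$, and $\|Y_n\|_{H^N}\lesssim\Lambda^N$ by ellipticity. The spectral theorem for $\tilde\A$ and Lemma~\ref{lemang} now yield
\[ \|F(\omega)\|+\frac{\|F(\tilde\omega)-F(\omega)\|}{|\tilde\omega-\omega|}\;\lesssim\;\sum_n\Lambda^N\|\Pi_n\Phi\|\;\lesssim\;(1+|\omega|)^{N+2}\,\|\Psi_0\|_{C^{N+2}}\:. \]
For $|\omega|>m$ we have $\rho^\sm=\rho$, so replacing $\Psi_0$ by $H\Psi_0$ multiplies $F$ by $\omega$. At the cost of finitely many derivatives of the data, $F$ and $F'$ are therefore integrable. The smooth part is $O(t^{-1})$.

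{\em The oscillating part.} Fix a mode $n$, set $\lambda=\lambda_n(\omega)$, and consider the threshold $\omega=m$. We treat $G^\osc$; its complex conjugate and the other threshold differ only in the sign of $t$. Let $\Lambda$ be large, and put
\[ \gamma=|\Gamma|\:,\qquad\psi=\arg\Gamma\:,\qquad\Theta=2\pi\nu+\psi\:. \]
On the support of $G^\osc$ we have $\nu'\gtrsim\tau^{-3/2}\gtrsim\Lambda^3$, whereas $|\psi'|\lesssim\Lambda$ by~\eqref{eta1} and $|\lambda_n'|\le|a|$. So $\Theta'$ is comparable to $\tau^{-3/2}$, and~\eqref{exact} holds almost everywhere. It gives
\[ G^\osc\,\Pi_n\Phi=A\;\mathfrak b(\gamma,\Theta)\qquad\text{with}\qquad\|A\|+\|A'\|\le e^{C\Lambda}\|\Phi\|\:. \]
Normalize $\|\Phi\|=1$, take $\sM=e^{C\Lambda}$, and split $A$ with the cutoff $\chi(2\tau/\tau_*)$. By Lemmas~\ref{lemang} and~\ref{lemunif}, Lemma~\ref{lemosc} applies to the part with $\tau\le\tau_*$, and $\eta_0\le\eta_*$.

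On the other part, $\Theta'$ and the number of periods are at most $e^{C\Lambda}$. With $\mathsf d=\operatorname{dist}(\Theta,2\pi\Z)$ we have $|1-\gamma e^{i\Theta}|\gtrsim\mathsf d+|\eta|$, whatever the sign of $\eta$. Thus
\[ |\mathfrak b|\lesssim\min\big(1,(\eta_*/\mathsf d)^{1/2}\big)\:,\qquad|d\mathfrak b/d\omega|\le e^{C\Lambda}/\mathsf d\:. \]
We estimate the integral either directly, or by removing the set $\mathsf d\le1/t$ and integrating by parts. This gives the bound $e^{C\Lambda}\min(\eta_*^{1/2},t^{-1}\log t)$.

For the finitely many remaining modes, $|\Gamma|<1$ at $\omega=m$ by Lemma~\ref{lemfar}~(ii). We apply Lemma~\ref{lemosc} with $\gamma=\Gamma$ and $\psi=0$. The part away from the threshold is $C^1$ and contributes $O(t^{-1})$.

Taking geometric means in the two minima, we find for every small $\varepsilon>0$ that the contribution of the mode $n$ is
\begin{equation} \label{modes}
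\begin{split}
&\lesssim e^{C\Lambda}\,\eta_*^{\varepsilon/2}\;t^{-1+\varrho+2\varepsilon}\qquad\text{at time $t$,}\\
&\lesssim e^{C\Lambda}\,\eta_*^{1/20}\;T^{-5/6}\qquad\text{in the root mean square over $[T,2T]$.}
\end{split}
\end{equation}
Since $\eta_*=\Lambda^{-c\Lambda}$, both bounds are summable over all modes. In view of~\eqref{varrho}, this proves (A) and the upper bound in (B).
\end{proof}

\section{Sharpness in the Mean and Failure of the Pointwise Rate}

We first compute the profile of a single mode, which is of the kind found in~\cite{FKSY2, PSV}. Let $A$ be a $C^1$ amplitude supported close to the threshold, and let $j\ge1$. The phase $t\tau+2\pi j\nu$ has a single stationary point, at $\tau\sim(\pi j\nu_0/t)^{2/3}$, with second derivative $\sim3t/(2\tau)$. The method of stationary phase gives, as $t\to+\infty$,
\begin{equation} \label{stat}
\int_{\omega<m}e^{-i\omega t}A\,\zeta^j\,d\omega=t^{-5/6}\,e^{-imt}\,e^{i\xi_jt^{1/3}}\,\big(c_0\,j^{1/3}A(m)+o(1)\big)\:,
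\end{equation}
where $\xi_j=3(\pi\nu_0j)^{2/3}$, and $c_0\neq0$ is independent of $j$ and $A$. By van der Corput's lemma the integral is $O(j^{1/3}t^{-5/6}\|A\|_{C^1})$ uniformly in $j$. So for a fixed mode we may sum the geometric series in~\eqref{exact} term by term. The conjugate terms have no stationary point and are $O(t^{-1})$. The other threshold gives similar expressions with the factor $e^{imt}$.

For $\Psi_0,\tilde\Phi\in\mathcal D_I$ and $\xi\in\R$, we define
\[ \mathcal F(t)=t^{5/6}\,e^{imt}\,\langle\tilde\Phi,\Psi(t)\rangle\:,\qquad\mathcal M(\xi)=\lim_{T\to\infty}\frac1T\int_T^{2T}\mathcal F(t)\,e^{-i\xi t^{1/3}}\,dt\:. \]
By the second bound in~\eqref{modes}, the limit can be taken mode by mode. Hence it exists, only the threshold $\omega=m$ contributes, and $\mathcal M(\xi)=0$ unless $\xi$ is one of the $\xi_j$.

\begin{proof}[Proof of the lower bounds in Theorem~\ref{main}]
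Take a mode $n$ with large $\Lambda$, and evaluate $\Lambda$, $X^H$, $\Gamma$ and $\eta$ at $\omega=m$. Then $0<\eta\le\eta_*$. Let $u_0$ be an interior point of $I$. Since $|X^H|\ge1$ and $|\partial_uX^H|\lesssim\Lambda|X^H|$, there is a function $v(u)$, namely a coordinate vector times a bump of height one and width $c/\Lambda$ at $u_0$, such that $|\int v^TX^H\,du|\gtrsim\Lambda^{-1}$. We choose
\[ \tilde\Phi=B\Psi_0=v\otimes Y_n(m)\:. \]
Then $\|\tilde\Phi\|\lesssim1$, and each norm $\|\Psi_0\|_{C^l}$ is bounded by a power of $\Lambda$. At $\omega=m$ the amplitudes of all other modes vanish. So~\eqref{exact} and~\eqref{stat} give
\begin{equation} \label{coef}
|\mathcal M(\xi_j)|\;\gtrsim\;\Lambda^{-2}\,j^{1/3}\,\eta\,|\Gamma|^{j-1}\:.
\end{equation}

Fix one such $\tilde\Phi$. The linear functional $\Psi_0\mapsto\mathcal M(\xi_1)$ is continuous by the upper bound in (B), and it is non-zero by~\eqref{coef}. Outside its kernel, the Schwarz inequality gives the lower bound in (B).

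For (C) we use the classical device of a Riesz product,
\[ \mathcal S(t)=\prod_{j\le1/\eta,\ j\text{ prime}}\Big(1+\cos\big(\xi_jt^{1/3}+\arg\mathcal M(\xi_j)\big)\Big)\;\ge\;0\:. \]
The cube roots of distinct cube-free integers are linearly independent over $\mathbb Q$, by a theorem of Besicovitch~\cite{Be}. Thus a signed sum of two or more $\xi_j$ with distinct prime indices is neither zero nor equal to any $\xi_{j'}$ with $j'\ge1$. It follows that $\mathcal S$ has time average one, and that $\mathcal F\mathcal S$ has time average $\frac12\sum|\mathcal M(\xi_j)|$, summed over the same primes. For $j\le1/\eta$ we have $|\Gamma|^{j-1}\gtrsim1$. By~\eqref{coef} and Chebyshev's bound for the number of primes,
\[ \sup_{t\ge1}\,t^{5/6}\,|\Psi(t)|_I\;\gtrsim\;\sup_{t\ge1}|\mathcal F(t)|\;\gtrsim\;\frac{\Lambda^{-2}\,\eta^{-1/3}}{\log(1/\eta)}\;\ge\;\Lambda^{c\Lambda}\:. \]
This exceeds every power of $\Lambda$. Hence the continuous seminorms $\Psi_0\mapsto t^{5/6}|\Psi(t)|_I$, $t\ge1$, are not equicontinuous on $\mathcal D_I$. By the Banach--Steinhaus theorem their supremum is infinite on a dense $G_\delta$ set. Since they are bounded on finite time intervals, (C) follows.
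\end{proof}

\end{document}
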